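\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,dsfont,times}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmS}{Theorem S (Sachpazis)}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\bs}{\boldsymbol}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\bar}[1]{\overline{#1}}
\renewcommand{\mod}[1]{\,({\rm mod}\,#1)}

\begin{document}

\title[Beyond the square-root barrier without Landau-Siegel zeroes]{Primes in arithmetic progressions beyond the square-root barrier without Landau-Siegel zeroes}
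\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\psi(x;q,a)$ be the sum of the von Mangoldt function over the integers $n\leq x$ with $n\equiv a\mod{q}$. Friedlander and Iwaniec, Sachpazis, and Wright evaluated $\psi(x;q,a)$ for all reduced classes $a$ and for $q$ somewhat larger than $\sqrt{x}$, assuming a Landau-Siegel zero. Such zeroes have since been shown not to exist. We remove the assumption for almost all smooth moduli: there is an absolute $\delta>0$ such that $\psi(x;q,a)\sim\psi(x)/\phi(q)$ holds simultaneously in every reduced class, for almost all $x^{\delta}$-smooth $q\leq x^{1/2+\delta}$. More precisely, we prove a theorem of Zhang type with the maximum over residue classes inside the sum over the moduli.
\end{abstract}

\maketitle

\section{Introduction}

For $x\geq2$ and coprime positive integers $a$ and $q$, put
\[
\psi(x;q,a)\coloneqq\sum_{\substack{n\leq x\\ n\equiv a\mod{q}}}\Lambda(n),\qquad \psi(x)\coloneqq\sum_{n\leq x}\Lambda(n).
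\]
One expects that $\psi(x;q,a)\sim\psi(x)/\phi(q)$ whenever $q\leq x^{1-\eps}$. The Generalized Riemann Hypothesis (GRH) gives this for $q\leq x^{1/2-\eps}$. In the same range, the Bombieri-Vinogradov theorem gives it unconditionally for almost all $q$ and all $a$. Neither says anything once $q$ exceeds $\sqrt x$.

Friedlander and Iwaniec \cite{fi} passed this barrier, reaching $q\leq x^{233/462}$, by assuming that $L(1,\chi)$ is extremely small for some real character $\chi$. Sachpazis \cite{sa} weakened their assumption as follows.

\begin{thmS}
Fix $\eps\in(0,1/100)$. Let $\chi$ be a primitive quadratic character modulo $D$ such that $L(s,\chi)$ vanishes at $1-1/(\eta\log D)$, where $\eta\geq\eta_0(\eps)$. If $x=D^V$ with $V\geq200/\eps$, then for $q\leq x^{58/115-\eps}$ and $(a,q)=1$,
\[
\psi(x;q,a)=\frac{\psi(x)}{\phi(q)}\bigg\{1-\mathds{1}_{D\mid q}\chi(a)+O_\eps\bigg(\frac{V^{16}}{\eta}+\exp\Big(-C_\eps\sqrt{V\log\eta}\Big)\bigg)\bigg\}.
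\]
\end{thmS}

Under the same assumption, Wright \cite{wr} raised $58/115$ to $30/59$. He also reached $16/31$ on average over $q$, with a maximum over $a$.

The standing of these results changed in 2026. OpenAI \cite{oa1} proved that $\eta$ is bounded by an absolute constant (see Kerr \cite{ke} and Granville \cite{gr} for simpler proofs), and in \cite{oa2} that
\begin{equation}\label{qrh}
\text{no Dirichlet $L$-function vanishes in the half-plane }\mathrm{Re}(s)>7/8.
\end{equation}
The hypothesis of Theorem S therefore cannot be met when $\eta_0$ is large, and the statement is vacuously true with any exponent in place of $58/115$. An improvement that says something about primes has to dispense with the zero.

The known unconditional results beyond $\sqrt x$ fall short of the conclusion of Theorem S, even for almost all moduli in a restricted family. Bombieri, Friedlander and Iwaniec \cite{bfi} fix the integer $a$. Zhang \cite{zh} and Polymath \cite{po} treat smooth squarefree moduli and allow $a$ to be large, but one integer $a$ has to serve for all $q$. The closest work is that of Maynard \cite{ma}, who bounds
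\[
\sum_q\max_{(a,q)=1}\bigg|\pi(x;q,a)-\frac{\pi(x)}{\phi(q)}\bigg|
\]
over moduli of size $x^{1/2+\delta}$ with a conveniently sized factor. His bound is
\[
O\big(\delta\pi(x)+x(\log\log x)^2/(\log x)^2\big),
\]
which is not an asymptotic formula when $\delta$ is fixed. He obtains strong error terms if the residue classes are partly constrained, or if the primes are replaced by a minorant.

For smooth moduli we obtain a strong error term for the primes themselves, with no constraint on the residue classes.

\begin{theorem}\label{maint}
There is an absolute constant $\delta>0$ such that, for all $A>0$ and $x\geq2$,
\begin{equation}\label{main}
\sum_{\substack{q\leq x^{1/2+\delta}\\ P^+(q)\leq x^\delta}}\ \max_{(a,q)=1}\bigg|\psi(x;q,a)-\frac{\psi(x)}{\phi(q)}\bigg|\ll_A\frac{x}{(\log x)^A}.
\end{equation}
Using \eqref{qrh}, the right-hand side may be replaced by $x^{1-\delta}$.
\end{theorem}

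The proof of \eqref{main} is independent of \cite{oa1,oa2}. Markov's inequality turns it into the following unconditional form of Theorem S.

\begin{corollary}\label{cor}
Let $A>0$ and $1\leq Q\leq x^{1/2+\delta}$. For all but $O_A(Q/(\log x)^A)$ of the $x^\delta$-smooth moduli $q\leq Q$, we have
\[
\psi(x;q,a)=\frac{\psi(x)}{\phi(q)}\bigg\{1+O\bigg(\frac1{(\log x)^A}\bigg)\bigg\}\qquad\text{for every $a$ coprime to $q$.}
\]
Using \eqref{qrh}, both occurrences of $(\log x)^A$ may be replaced by $x^{\delta/2}$.
\end{corollary}

By Dickman's theorem, these moduli form a positive proportion of the integers up to $x^{1/2+\delta}$. To our knowledge, no asymptotic formula valid in all reduced classes was previously available for moduli of this size, even under GRH.

The result is weaker than the conclusion of Theorem S in two respects. It covers almost all smooth moduli rather than all moduli. Also, the value of $\delta$ given by the proof, though effective, is far smaller than the $1/230$ of Theorem S. The asymptotic formula for every modulus $q\leq x^{1/2+\delta}$ remains open.

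We use Linnik's dispersion method as arranged in \cite{bfi,zh,po}, and we set aside the characters of small conductor as Drappeau does in \cite{dr}. Short exponential sums are estimated by the $q$-van der Corput method of Heath-Brown \cite{hb} and Graham and Ringrose \cite{gri}. It was observed in \cite{po} that this method makes bilinear estimates sufficient for a theorem of Zhang type. Gaining uniformity in $a$ through further applications of the Cauchy-Schwarz inequality goes back to Maynard \cite{ma}, and Subsection \ref{unbal} is an argument of that kind. The main new step is Subsection \ref{bal}. It treats products of two factors that are both very close to $\sqrt x$, a case that contributes to the term $\delta\pi(x)$ in \cite{ma}. There we take the trace of a high power of a matrix, a device used in another arithmetic setting by Helfgott and Radziwi\l\l\ \cite{hr}.

\subsection*{Notation}
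We write $e(t)=e^{2\pi it}$, $e_p(t)=e(t/p)$, and $\|t\|$ for the distance from $t$ to $\Z$. The largest prime factor of $n$ is $P^+(n)$, the divisor function is $\tau$, and the conductor of $\chi$ is $\cond\chi$. Under a summation sign, $n\sim N$ means $N<n\leq2N$. A bar over an integer denotes its inverse to the modulus at hand. Throughout, $x$ is large, $\delta$ is a sufficiently small absolute constant, and $\eps>0$ is arbitrarily small and may change from line to line.

We fix a smooth function $w:\mathbb R\to[0,1]$ that is supported on $[1/2,3]$ and equals $1$ on $[1,2]$, and we put $\widehat w(\xi)=\int w(y)e(-\xi y)\,dy$.

\section{The guiding idea, the initial reduction, and an outline of the proof}

\subsection{The guiding idea}\label{idea}
From now on the modulus is called $d$, and $a_d$ is a class at which the maximum in \eqref{main} is attained. To count products $mn\equiv a_d\mod d$ with $n\sim N$, one factors $d=rq$ with $r$ a little smaller than $N$, fixes $r$, and applies the Cauchy-Schwarz inequality in $m$. This produces the pair of congruences
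\[
mn'\equiv a_{rq}\mod{rq},\qquad mn\equiv a_{rq'}\mod{rq'},
\]
which are compatible only if $na_{rq}\equiv n'a_{rq'}\mod r$. In Zhang's setting this condition reads $n\equiv n'\mod r$ and does not involve $q$ or $q'$. In ours it ties all four variables together.

We group $q$ with $n$ and $q'$ with $n'$, although they come from different congruences. The compatibility condition then says that the matrix with rows $(q,n)$ and columns $(q',n')$ is block diagonal, with one block for each $t\in(\Z/r\Z)^*$. The blocks are small and there are many of them. We can therefore bound their norms by averaging traces over $t$, whatever the classes $a_d$ may be.

\subsection{The initial reduction}
Put $z\coloneqq x^{4\delta}$ and
\[
u_d(y)\coloneqq\frac1{\phi(d)}\sum_{\substack{\chi\mod d\\ \cond\chi>z}}\bar\chi(a_d)\chi(y).
\]
This function is $d$-periodic, is supported on the reduced classes, and has mean zero. At most $z\tau(d)$ characters modulo $d$ have conductor at most $z$, so
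\begin{equation}\label{l1}
\sum_{y\mod d}|u_d(y)|\leq2z\tau(d).
\end{equation}

Write $\psi(x,\chi)=\sum_{n\leq x}\Lambda(n)\chi(n)$. By orthogonality and passage to primitive characters, the left-hand side of \eqref{main} is
\[
\ll\sum_{\substack{d\leq x^{1/2+\delta}\\ P^+(d)\leq x^\delta}}\bigg|\sum_{n\leq x}\Lambda(n)u_d(n)\bigg|+\log x\sum_{1<f\leq z}\frac1{\phi(f)}\ \sideset{}{^*}\sum_{\chi\mod f}|\psi(x,\chi)|+z(\log x)^3.
\]
The middle term is $O_A(x/(\log x)^A)$, as shown in the proof of the Bombieri-Vinogradov theorem \cite[Chapter 28]{da}. With \eqref{qrh}, the explicit formula gives $\psi(x,\chi)\ll x^{7/8}(\log x)^2$, and the middle term is $O(zx^{7/8+\eps})$. Both assertions of Theorem \ref{maint} thus follow from
\begin{equation}\label{goal}
\sum_{\substack{d\leq x^{1/2+\delta}\\ P^+(d)\leq x^\delta}}\bigg|\sum_{n\leq x}\Lambda(n)u_d(n)\bigg|\ll x^{1-2\delta+\eps}.
\end{equation}

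By \eqref{l1}, we have the trivial estimate
\begin{equation}\label{triv}
\sum_{y\leq y_0}|u_d(y)|\ll x^\eps z(y_0/d+1).
\end{equation}
The sum of $1/d$ over the $d\leq x$ whose squarefull part exceeds $x^{12\delta}$ is $O(x^{-6\delta}\log x)$, so these moduli contribute acceptably to \eqref{goal}. Let $\CD$ be the set of the remaining moduli.

We apply Vaughan's identity \cite[Chapter 24]{da} with both parameters equal to $x^{1/3}$. Apart from a negligible term supported on $[1,x^{1/3}]$, it expresses $\Lambda$ through convolutions $\alpha\ast\beta$ with coefficients $O(x^\eps)$, of two kinds.

In the first kind, $\beta$ is supported on $[1,x^{1/3}]$ and $\alpha$ is $1$ or $\log$. For fixed $n$, the sum of $u_d(mn)$ over any interval of $m$ is $O(z\tau(d))$, by \eqref{l1} and the vanishing of the mean. These terms contribute $O(x^{5/6+5\delta+\eps})$.

In the second kind, one variable lies in $(x^{1/3},x^{2/3}]$. We split into ranges $m\sim M$, $n\sim N$ with $MN\leq x$. The ranges with $MN<x^{1-6\delta}$ are acceptable by \eqref{triv}. In the others, Perron's formula removes the condition $mn\leq x$ at the cost of a factor $\log x$ and a twist of the coefficients by $(mn)^{it}$. Hence \eqref{goal} is a consequence of the next statement.

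\begin{proposition}\label{bil}
Suppose that
\begin{equation}\label{MN}
M\geq N\geq x^{3/10},\qquad x^{1-6\delta}\leq MN\leq x,
\end{equation}
and that $|\alpha_m|,|\beta_n|\leq1$. Then
\[
\sum_{d\in\CD}\bigg|\sum_{m\sim M}\sum_{n\sim N}\alpha_m\beta_nu_d(mn)\bigg|\ll x^{1-2\delta+\eps}.
\]
\end{proposition}

\subsection{An outline of the remaining sections}
Section \ref{prep} collects estimates for character sums and exponential sums. In Section \ref{rem} we carry out the idea of Subsection \ref{idea} and bound the remainder term of the dispersion method. Section \ref{final} deduces Proposition \ref{bil}.

\section{Preparatory lemmas}\label{prep}

\subsection{Characters of intermediate conductor}
Write $S_\alpha(\chi)=\sum_{m\sim M}\alpha_m\chi(m)$ and $S_\beta(\chi)=\sum_{n\sim N}\beta_n\chi(n)$.

\begin{lemma}\label{ls}
Under the hypotheses of Proposition \ref{bil},
\[
\sum_{d\leq x}\frac1{\phi(d)}\sum_{\substack{\chi\mod d\\ z<\cond\chi\leq x^{1/2-2\delta}}}|S_\alpha(\chi)S_\beta(\chi)|\ll x^{1-2\delta+\eps}.
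\]
\end{lemma}

\begin{proof}
Write $d=fg$ with $f=\cond\chi$, so that $\phi(d)\geq\phi(f)\phi(g)$. Fix $g$ and restrict the coefficients to integers coprime to $g$. By the Cauchy-Schwarz inequality and the large sieve \cite[Theorem 7.13]{ik}, the conductors $f\sim F$ contribute
\[
\ll\frac{(F^2+M)^{1/2}(F^2+N)^{1/2}x^{1/2}}{\phi(g)F}\ll\frac{x^{1/2}(F+M^{1/2})+x/F}{\phi(g)}.
\]
Since $M\leq x^{7/10}$, summing over $g$ and dyadic $F$ gives the lemma.
\end{proof}

\subsection{Poisson summation and complete sums}
For all integers $b$ and $s\geq1$,
\begin{equation}\label{poi}
\sum_{m\equiv b\mod s}w\Big(\frac mM\Big)-\widehat w(0)\frac Ms=\frac Ms\sum_{h\neq0}\widehat w\Big(\frac{hM}s\Big)e\Big(\frac{hb}s\Big),\qquad \frac Ms\sum_{h\neq0}\Big|\widehat w\Big(\frac{hM}s\Big)\Big|\ll1.
\end{equation}
We also need two forms of Weil's bound, for which see \cite[Corollary 11.12]{ik} and \cite{pe}.

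\begin{lemma}\label{weil}
\begin{enumerate}[(a)]
\item For all integers $b,c$ and $r\geq1$,
\[
\bigg|\sum_{t\in(\Z/r\Z)^*}e\Big(\frac{bt+c\bar t}{r}\Big)\bigg|\leq\tau(r)\,r^{1/2}(b,c,r)^{1/2}.
\]
\item Let $p$ be prime, and let $G\in\mathbb F_p(y)$ be a non-zero rational function that vanishes at infinity and has at most $\ell$ poles, all simple. Then $\sum_{y}e_p(G(y)+by)\ll_\ell p^{1/2}$ for every $b$, where $y$ runs over the elements of $\mathbb F_p$ other than the poles.
\end{enumerate}
\end{lemma}

\subsection{Short sums to smooth moduli}
The next lemma is a version of the Graham-Ringrose estimate in which most of the local factors are arbitrary.

\begin{lemma}\label{short}
Let $B\geq1$ be an integer, put $c(B)\coloneqq2^{-8B}/10$, and let $U\geq2$. Let $s\leq U^B$ be a positive integer with no prime power factor exceeding $U^{1/10}$. For each $p^\nu\,\|\,s$, let $f_p$ be a $p^\nu$-periodic function with $|f_p|\leq1$.

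Suppose that $s_0\geq U^{1/2}$ is a product of distinct primes $p\,\|\,s$, for each of which
\[
f_p(y)=e_p\bigg(\frac{\rho_p}{y+b_p}+\frac{\rho_p'}{y+b_p'}\bigg)\quad\text{whenever }p\nmid(y+b_p)(y+b_p'),
\]
with $\rho_p+\rho_p'\not\equiv0\mod p$. Then, for every interval $I$ of length at most $U$,
\[
S\coloneqq\sum_{y\in I}\prod_{p\mid s}f_p(y)\ll_BU^{1-c(B)}.
\]
\end{lemma}

\begin{proof}
Choose $s_1\mid s_0$ with $U^{1/4}\leq s_1\leq U^{7/20}$. Grouping prime powers greedily, write $s/s_1=m_1\cdots m_J$, where $J=8B$ and the $m_j\leq U^{1/4}$ are pairwise coprime (some may equal $1$). Let $V=\lfloor U^{1/2}\rfloor$.

Suppose that $f$ and $g$ are bounded by $1$, that $f$ has period $m\leq U^{1/4}$, and that $g$ is supported on an interval of length $U$. Then $V\sum_yf(y)g(y)=\sum_yf(y)\sum_{1\leq h\leq V}g(y+hm)$, and the Cauchy-Schwarz inequality gives
\[
\bigg|\frac1U\sum_yf(y)g(y)\bigg|^2\ll\frac1V+\frac1V\sum_{1\leq h\leq V}\bigg|\frac1U\sum_yg(y+hm)\bar{g(y)}\bigg|.
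\]
Applying this with $m=m_1,\dots,m_J$ in turn removes the factors with $p\nmid s_1$. We obtain
\begin{equation}\label{vdc}
\bigg(\frac{|S|}U\bigg)^{2^J}\ll_B\frac1V+\frac1{V^J}\sum_{1\leq h_1,\dots,h_J\leq V}\frac{|S_{\bs h}|}U,\qquad S_{\bs h}=\sum_{y\in I_{\bs h}}\prod_{p\mid s_1}f_{p,\bs h}(y),
\end{equation}
where $I_{\bs h}$ is a subinterval of $I$. Here $f_{p,\bs h}$ is $p$-periodic and bounded by $1$. Outside $O_B(1)$ classes modulo $p$ it equals $e_p(G_p(y))$, where $G_p$ is the $J$-fold difference of $\rho_p/(y+b_p)+\rho'_p/(y+b'_p)$ with steps $h_1m_1,\dots,h_Jm_J$.

The function $G_p$ has at most $2^{J+1}$ poles, all simple, and its expansion at infinity begins with
\[
(-1)^JJ!\,(\rho_p+\rho_p')\,h_1m_1\cdots h_Jm_J\,y^{-J-1}.
\]
Thus Lemma \ref{weil}(b) applies when $p>J$ and $p\nmid h_1\cdots h_J$. Completing the sum and using the Chinese Remainder Theorem, we find that
\[
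S_{\bs h}\ll_B(U/s_1+\log s_1)\,s_1^{1/2+\eps}(s_1,h_1\cdots h_J)^{1/2}.
\]
Since $\sum_{h\leq V}(s_1,h)\leq V\tau(s_1)$, the right-hand side of \eqref{vdc} is $O_B(U^{-1/10})$, as required.
\end{proof}

\section{The remainder term of the dispersion method}\label{rem}

We fix the absolute constants
\[
c_1\coloneqq c(3),\qquad k_0\coloneqq2\lceil3/c_1\rceil,\qquad\kappa\coloneqq\frac1{200k_0},\qquad\sigma\coloneqq\frac{c_1\kappa}{12},
\]
and we take $\delta$ sufficiently small in terms of them.

Let $M,N$ satisfy \eqref{MN}. Let $r$ be a positive integer with no prime power factor exceeding $x^{12\delta}$, and let $Q$ satisfy
\begin{equation}\label{rQ}
\tfrac12x^{1/2-2\delta}\leq rQ\leq x^{1/2+\delta}.
\end{equation}
Let $\CQ\subseteq(Q,2Q]$ be a set of squarefree $x^\delta$-smooth integers coprime to $r$. In this section, $a_q$ and $a_q'$ denote arbitrary integers coprime to $rq$, one pair for each $q\in\CQ$.

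Suppose that $q,q'\in\CQ$, that $(nn',r)=1$, and that $na_q\equiv n'a'_{q'}\mod r$. If $(q,q')=(n',q)=(n,q')=1$, we define
\[
\Delta(q,n;q',n')\coloneqq\sum_{\substack{mn'\equiv a_q\mod{rq}\\ mn\equiv a'_{q'}\mod{rq'}}}w\Big(\frac mM\Big)-\frac{\widehat w(0)M}{rqq'}.
\]
The variable $m$ runs over a single class modulo $rqq'$. If one of the three coprimality conditions fails, we put $\Delta(q,n;q',n')=0$.

\begin{proposition}\label{key}
Put $K\coloneqq N/r$, and assume one of the following:
\begin{enumerate}[(a)]
\item $N\geq x^{1/2-\sigma}$ and $x^{\kappa/3}\leq K\leq x^{2\kappa}$;
\item $N<x^{1/2-\sigma}$ and $1\leq K\leq x^{101\delta}$.
\end{enumerate}
Then, for all coefficients $\xi_q,\xi'_q,\beta_n,\beta'_n$ bounded by $1$,
\[
\CR\coloneqq\sum_{q,q'\in\CQ}\ \sum_{\substack{n,n'\sim N,\ (nn',r)=1\\ na_q\equiv n'a'_{q'}\mod r}}\xi_q\xi'_{q'}\beta_n\beta'_{n'}\,\Delta(q,n;q',n')\ll x^{-20\delta}MK^2.
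\]
\end{proposition}

The proof occupies the next three subsections. We use the abbreviations
\begin{equation}\label{LYX}
L\coloneqq\frac Mr\geq K,\qquad Y\coloneqq\frac QK=\frac{rQ}N\gg x^{-2\delta},\qquad X\coloneqq\frac{(rQ)^2}{MN}\leq x^{8\delta},
\end{equation}
where the inequalities follow from \eqref{MN} and \eqref{rQ}.

\subsection{The decomposition into blocks}
Let $W(n)=w(n/N)$ in case (a), and let $W$ be the indicator function of $(N,2N]$ in case (b). For $t\in(\Z/r\Z)^*$, consider the finite real matrix
\[
\CK_t\coloneqq\Big(W(n)^{1/2}\,\Delta(q,n;q',n')\,W(n')^{1/2}\Big).
\]
Its rows are the pairs $(q,n)$ with $na_q\equiv t\mod r$, its columns are the pairs $(q',n')$ with $n'a'_{q'}\equiv t\mod r$, and $n,n'$ lie in the support of $W$.

The sum $\CR$ is the sum over $t$ of the bilinear forms $\CK_t$ evaluated at the vectors $(\xi_q\beta_n)$ and $(\xi'_{q'}\beta'_{n'})$, which are supported on $n,n'\in(N,2N]$. As $K\geq1$, these vectors have squared norm $O(QK)$. For any even $k\geq4$, H\"older's inequality therefore gives
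\[
\CR\ll QK\sum_t\|\CK_t\|_{\rm op}\leq rQK\,T_k^{1/k},\qquad T_k\coloneqq\frac1r\sum_{t\in(\Z/r\Z)^*}\Tr\big((\CK_t\CK_t^{\mathsf T})^{k/2}\big).
\]
Since $rQK\cdot L/Y=MK^2$, it suffices to show that, for one such $k$,
\begin{equation}\label{aim}
T_k^{1/k}\ll x^{-20\delta}L/Y=x^{-20\delta}Q/X.
\end{equation}

Take indices modulo $k$. Given $\bs q\in\CQ^k$, write $a_i=a_{q_i}$ for odd $i$ and $a_i=a'_{q_i}$ for even $i$. Expanding the trace, we have
\begin{equation}\label{trace}
T_k=\sum_{\substack{\bs q\in\CQ^k\\ (q_i,q_{i+1})=1\ \forall i}}\frac1r\sum_{t\in(\Z/r\Z)^*}\ \sum_{\substack{n_1,\dots,n_k\\ n_i\equiv t\bar{a_i}\mod r}}\ \prod_{i=1}^kW(n_i)\Delta_i.
\end{equation}
Here $\Delta_i=0$ unless $(n_i,q_{i+1})=(n_{i+1},q_i)=1$. In that case, $\Delta_i$ is the left-hand side of the identity in \eqref{poi} for the class modulo $rq_iq_{i+1}$ defined by
\begin{equation}\label{edge}
m\equiv a_ia_{i+1}\bar t\mod r,\qquad mn_i\equiv a_{i+1}\mod{q_{i+1}},\qquad mn_{i+1}\equiv a_i\mod{q_i}.
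\end{equation}

\subsection{Analysis of the trace -- Part I: Factors of nearly equal size}\label{bal}
We treat case (a) with $k=k_0$. Now $Y\leq x^{\sigma+\delta}\leq x^{\kappa/12}$, and so
\begin{equation}\label{sizes}
Q\leq L^{5/4},\qquad Q\leq x^{3\kappa},\qquad r\geq x^{2/5}.
\end{equation}
We shall save a factor $L^{c_1}$ on each of the $k$ terms $\Delta_i$, and lose only about $Q^2$ in total.

\smallskip
\emph{Step 1: Fourier expansion of $\Delta_i$.} For $u\mod{q_{i+1}}$ and $v\mod{q_i}$, let
\[
g(m)\coloneqq\mathds 1_{(m,q_iq_{i+1})=1}\,e\Big(-\frac{ua_{i+1}\bar m}{q_{i+1}}-\frac{va_i\bar m}{q_i}\Big),
\]
and let $\langle g\rangle$ be the mean of $g$ over a period. For $\nu\mod r$, put
\[
F_i(\nu;u,v)\coloneqq\sum_{m\equiv\nu\mod r}w\Big(\frac mM\Big)g(m)-\widehat w(0)L\langle g\rangle.
\]
For fixed $t$, the quantity $\Delta_i$ depends only on $n_i\mod{q_{i+1}}$ and $n_{i+1}\mod{q_i}$. By \eqref{edge} and Fourier inversion,
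\begin{equation}\label{four}
\Delta_i=\frac1{q_iq_{i+1}}\sum_{u_i=1}^{q_{i+1}}\sum_{v_i=1}^{q_i}F_i(a_ia_{i+1}\bar t;u_i,v_i)\,e\Big(\frac{u_in_i}{q_{i+1}}+\frac{v_in_{i+1}}{q_i}\Big).
\end{equation}

We claim that, uniformly in all the arguments,
\begin{equation}\label{Fsup}
F_i(\nu;u,v)\ll L^{1-c_1}.
\end{equation}
Let $U=4L$, and let $s_0$ be the product of the primes $p\mid q_{i+1}$ with $p\nmid u$ and the primes $p\mid q_i$ with $p\nmid v$.

Suppose first that $s_0\geq U^{1/2}$. Then $|\langle g\rangle|\leq1/s_0$. By \eqref{sizes}, Lemma \ref{short} applies to $y\mapsto g(\nu+ry)$ with $s=q_iq_{i+1}$, $B=3$, $\rho'_p=0$ and $b_p'=b_p$. Partial summation gives \eqref{Fsup}.

Suppose next that $s_0<U^{1/2}$. We detect coprimality to $q_iq_{i+1}/s_0$ by M\"obius inversion and split into classes modulo $s_0$. This writes $g$ as a combination, with coefficients bounded by $1$, of at most $s_0\tau(q_iq_{i+1})$ indicator functions of classes to moduli dividing $q_iq_{i+1}$. By \eqref{poi}, we get $F_i\ll L^{1/2+\eps}$. This proves \eqref{Fsup}.

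We record a second property of $F_i$. Splitting $m$ into classes modulo $q_iq_{i+1}$ and applying \eqref{poi} shows that
\begin{equation}\label{Fl1}
F_i(\nu;u,v)=\sum_{h\mod r}C_h\,e(h\nu/r),\qquad\sum_{h\mod r}|C_h|\ll Q^2,
\end{equation}
where the $C_h$ do not depend on $\nu$.

\smallskip
\emph{Step 2: The sums over the $n_i$.} After we insert \eqref{four} into \eqref{trace}, the variable $n_i$ appears only in $w(n_i/N)e(\theta_in_i)$, where $\theta_i=u_i/q_{i+1}+v_{i-1}/q_{i-1}$. By Poisson summation,
\[
\sum_{n_i\equiv t\bar{a_i}\mod r}w\Big(\frac{n_i}N\Big)e(\theta_in_i)=K\sum_{j_i\in\Z}\widehat w\big(K(j_i-r\theta_i)\big)\,e\Big(\frac{j_it\bar{a_i}}r\Big).
\]
Let $\ell_i=\mathrm{lcm}(q_{i-1},q_{i+1})$ and $b_i=\ell_i(j_i-r\theta_i)\in\Z$. Then $j_i\equiv b_i\bar{\ell_i}\mod r$. Since $(r,\ell_i)=1$, the integer $b_i$ determines $\theta_i$ modulo $1$. Each value of $b_i$ therefore arises from exactly $q_{i-1}q_{i+1}/\ell_i$ triples $(u_i,v_{i-1},j_i)$.

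With $\lambda=\lambda(\bs q,\bs b)\coloneqq\sum_{i}b_i\bar{a_i\ell_i}\mod r$, the sum over $t$ becomes
\[
\frac1r\sum_{t\in(\Z/r\Z)^*}e\Big(\frac{\lambda t}r\Big)\prod_{i=1}^kF_i(a_ia_{i+1}\bar t;u_i,v_i).
\]
This is always $O(L^{k(1-c_1)})$, by \eqref{Fsup}. When $(\lambda,r)\leq x^{1/5}$, it is also $O(Q^{2k}x^{-1/10+\eps})$, by \eqref{Fl1}, Lemma \ref{weil}(a) and \eqref{sizes}.

We majorize $|\widehat w|$ by a constant multiple of
\[
\Phi(y)\coloneqq\Big(\frac{\sin\pi y}{\pi y}\Big)^2+\Big(\frac{\sin\pi(y+1/2)}{\pi(y+1/2)}\Big)^2\asymp\frac1{1+y^2},
\]
and we put $\omega_i(b)=(K/\ell_i)\Phi(Kb/\ell_i)\geq0$. The Fourier transform of $\Phi$ is bounded and supported on $[-1,1]$, and $K/\ell_i\leq1/Y\ll x^{2\delta}$. Poisson summation thus gives
\begin{equation}\label{omega}
\sum_{b\in\Z}\omega_i(b)e(b\theta)\ll x^{2\delta}\,\mathds 1_{\|\theta\|\leq K/\ell_i}\qquad(\theta\in\mathbb R).
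\end{equation}

The factors $q_{i-1}q_{i+1}$ in the multiplicities cancel the denominators in \eqref{four}. Combining the two bounds for the sum over $t$, we arrive at
\begin{equation}\label{Tk}
T_k\ll Q^{3k}x^{2k\delta-1/10+\eps}+L^{k(1-c_1)}\sum_{\substack{r_1\mid r\\ r_1>x^{1/5}}}\mathcal N(r_1),
\end{equation}
where
\[
\mathcal N(r_1)\coloneqq\sum_{\bs q\in\CQ^k}\ \sum_{\substack{\bs b\in\Z^k\\ r_1\mid\lambda(\bs q,\bs b)}}\ \prod_{i=1}^k\omega_i(b_i).
\]
The first term in \eqref{Tk} is $O(1)$, because $Q^{3k}x^{2k\delta}\leq x^{10k\kappa}=x^{1/20}$.

\smallskip
\emph{Step 3: Bounding $\mathcal N(r_1)$.} We detect the condition $r_1\mid\lambda$ with additive characters and use \eqref{omega}. This yields
\[
\mathcal N(r_1)\ll\frac{x^{2k\delta}}{r_1}\sum_{y\mod{r_1}}\#\bigg\{\bs q\in\CQ^k:\ \bigg\|\frac{y\,\bar{a_i\ell_i}}{r_1}\bigg\|\leq\frac K{\ell_i}\ \text{ for all }i\bigg\}.
\]
For $y\equiv0$, the cardinality is $O(Q^k)$, and $Q^k\leq r_1$.

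Let $y\not\equiv0$, and let $y_i\in[1,r_1-1]$ be the residue of $y\bar{a_i}$ modulo $r_1$. For given $y$ and $i$, it depends only on $q_i$. The $i$-th condition says that $y_i$ is congruent modulo $r_1$ to a multiple of $\ell_i$ of absolute value at most $r_1K$. Hence
\[
q_{i-1}\mid y_i+r_1j\quad\text{and}\quad q_{i+1}\mid y_i+r_1j\qquad\text{for some integer }|j|\leq K+1.
\]
Once $q_{i-1}$ and $q_i$ are known, the first divisibility fixes $j$ modulo $q_{i-1}$, which leaves $O(1+K/Q)=O(x^{2\delta})$ values of $j$. The integer $y_i+r_1j$ is non-zero, so the second divisibility leaves $O(x^\eps)$ values of $q_{i+1}$ for each $j$.

Starting from $q_1,q_2$ and taking $i=2,\dots,k-1$, we see that there are $O(Q^2x^{2k\delta+\eps})$ tuples $\bs q$. Consequently $\mathcal N(r_1)\ll Q^2x^{4k\delta+\eps}$.

We insert this into \eqref{Tk}. Since $Q^2\leq L^3$ and $k\geq6/c_1$, we get $T_k^{1/k}\ll x^{5\delta}L^{1-c_1/2}$. Finally, $L^{c_1/2}\geq x^{c_1\kappa/6}=x^{2\sigma}$ and $Y\leq x^{\sigma+\delta}$, so
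\[
T_k^{1/k}\ll x^{6\delta-\sigma}L/Y.
\]
This proves \eqref{aim} in case (a).

\subsection{Analysis of the trace -- Part II: Factors of unequal size}\label{unbal}
We treat case (b) with $k=4$. By \eqref{MN} and \eqref{rQ},
\[
x^{\sigma/2}\leq Q\leq x^{1/5+102\delta}\leq r.
\]
We shall prove that
\begin{equation}\label{T4}
T_4\ll(QK)^4x^{-c_2}
\end{equation}
for some $c_2>0$ that depends on $\sigma$ but not on $\delta$. As $KX\leq x^{109\delta}$, this gives \eqref{aim} for small $\delta$.

\smallskip
\emph{Step 1: Exponential sums over a lattice.} Let $H=rQ^2/M=KX$. We expand each $\Delta_i$ by \eqref{poi}, with frequency $h_i\neq0$. The coefficients are $O(H^{-1}(1+|h_i|/H)^{-2})$ uniformly in $\bs q$, and these majorants have bounded sum. The terms with some $|h_i|>x$ contribute $O((QK)^4H/x)$ to $T_4$. It is therefore enough to fix $h_1,\dots,h_4$ with $0<|h_i|\leq x$ and to show that
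\begin{equation}\label{latsum}
\sum_{\substack{\bs q\in\CQ^4\\ (q_i,q_{i+1})=1\ \forall i}}\bigg|\sum_{\bs n\in\Gamma\cap(N,2N]^4}f(\bs n)\bigg|\ll r(QK)^4x^{-c_2}.
\end{equation}
Here the sum over $t$ has been absorbed into the lattice
\[
\Gamma\coloneqq\{\bs n\in\Z^4:\ a_1n_1\equiv a_2n_2\equiv a_3n_3\equiv a_4n_4\mod r\},
\]
which has $O(rK^4)$ points in $(N,2N]^4$. The function $f$ is the product of the four exponentials and of the coprimality conditions, including $(n_1,r)=1$.

Let $s=\mathrm{lcm}(r,q_1,\dots,q_4)\leq x^2$. By \eqref{edge} and the Chinese Remainder Theorem, $f=\prod_{p^\nu\|s}f_p$, where $|f_p|\leq1$ and $f_p(\bs n)$ depends only on $\bs n\mod{p^\nu}$. If $p\mid q_2$ and $p\nmid q_4$, then
\begin{equation}\label{fp}
f_p(\bs n)=\mathds 1_{p\nmid n_1n_3}\,e_p\bigg(A_p\Big(\frac{h_1}{q_1n_1}+\frac{h_2}{q_3n_3}\Big)\bigg),\qquad A_p=a_2\,\bar{rq_2/p}\not\equiv0\mod p.
\end{equation}

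\smallskip
\emph{Step 2: A short vector along which $f$ oscillates.} Put $U=Q^{1/32}$. For $y\mod r$, let $v_i$ be a residue of $y\bar{a_i}$ modulo $r$ of least absolute value, taken positive in case of a tie. Then $\bs v=(v_1,\dots,v_4)\in\Gamma$. Call $y$ \emph{short} if all $|v_i|\leq r/U^2$.

Divide $(\mathbb R/\Z)^4$ into $\lceil U^2\rceil^4$ equal cubes. Taking differences within the cube that contains the most points $\bs v/r$, we see that for every $\bs q$ there are $\gg r/U^8=rQ^{-1/4}$ short values of $y$.

Call a pair $(y,\bs q)$ \emph{bad} if $(q_2,\Theta)>Q^{1/2}$, where
\[
\Theta\coloneqq q_4v_1v_3(h_1q_3v_3+h_2q_1v_1).
\]
Note that $v_i$ depends only on $y$ and $q_i$, so $\Theta$ does not depend on $q_2$. We count the bad pairs in three groups.
\begin{itemize}
\item There are $O(Q^4)$ pairs with $y\equiv0$. For all other pairs, $v_1v_3\neq0$.
\item If $y\not\equiv0$ and $\Theta=0$, then $q_3$ divides the non-zero integer $h_2q_1v_1$. There are $O(rQ^3x^\eps)$ such pairs.
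\item If $\Theta\neq0$, then $(q_2,\Theta)>Q^{1/2}$ for at most $2\tau(|\Theta|)Q^{1/2}$ values of $q_2$. There are $O(rQ^{7/2}x^\eps)$ such pairs.
\end{itemize}
As $r\geq Q$, there are $O(rQ^{7/2}x^\eps)$ bad pairs in all. Hence, with $O(Q^{15/4}x^\eps)$ exceptions, every $\bs q$ admits a short $y$ such that $(y,\bs q)$ is not bad. The exceptions contribute $O(r(QK)^4x^{-\sigma/10})$ to \eqref{latsum}.

\smallskip
\emph{Step 3: Summation along this vector.} Fix a non-exceptional $\bs q$ and such a $y$. Translation by $j\bs v$ with $1\leq j\leq U$ preserves $\Gamma$ and moves each coordinate by at most $r/U$. It thus changes the inner sum in \eqref{latsum} by $O(rK^3/U)$, and
\[
\sum_{\bs n\in\Gamma\cap(N,2N]^4}f(\bs n)=\frac1{\lfloor U\rfloor}\sum_{\bs n\in\Gamma\cap(N,2N]^4}\ \sum_{1\leq j\leq U}f(\bs n+j\bs v)+O(rK^3/U).
\]

Let $s_0=q_2/(q_2,\Theta)\geq Q^{1/2}$. For $p\mid s_0$ we have $p\nmid\Theta$. By \eqref{fp}, the function $j\mapsto f_p(\bs n+j\bs v)$ then has the form required in Lemma \ref{short}, with
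\[
\rho_p+\rho_p'\equiv A_p\,\frac{h_1q_3v_3+h_2q_1v_1}{q_1q_3v_1v_3}\not\equiv0\mod p.
\]
Since $U\geq x^{\sigma/64}$ and $\delta$ is small, the lemma applies with $B=\lceil128/\sigma\rceil$. The inner sum in \eqref{latsum} is therefore $O(rK^4U^{-c(B)})$.

This proves \eqref{latsum} and \eqref{T4} with $c_2=\sigma c(B)/64$, and the proof of Proposition \ref{key} is complete.\qed

\section{Proof of Theorem \ref{maint}: The bilinear estimate}\label{final}

It remains to prove Proposition \ref{bil}.

\subsection{Factoring the moduli}
Lemma \ref{ls} deals with the moduli $d\leq x^{1/2-2\delta}$, so let $d\in\CD$ be larger. Set
\[
K_0\coloneqq\begin{cases}x^\kappa&\text{if }N\geq x^{1/2-\sigma},\\ x^{100\delta}&\text{if }N<x^{1/2-\sigma}.\end{cases}
\]
Starting from the squarefull part of $d$ and attaching the other primes one at a time, we find a factorization $d=rq$ with
\[
\frac N{K_0x^\delta}<r\leq\frac N{K_0},\qquad q\text{ squarefree},\qquad(q,r)=1.
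\]
We fix one such factorization for each $d$.

Let $\gamma_{r,q}$ be the part of $u_d$ that comes from the characters whose component modulo $q$ has conductor greater than $z$. The other characters in $u_d$ have conductor in $(z,rz]$, and $rz\leq x^{1/2-2\delta}$. By Lemma \ref{ls}, we may replace $u_d$ by $\gamma_{r,q}$.

Fix $r$ and a dyadic parameter $Q$. Let $\CQ$ be the set of the $q\in(Q,2Q]$ that occur with this $r$, and write $\gamma_q=\gamma_{r,q}$. If $\CQ$ is non-empty, then \eqref{rQ} holds, and $K=N/r$ lies in $[K_0,K_0x^\delta]$. The function $\gamma_q$ is the indicator of one class modulo $r$ times the analogue of $u_d$ for the modulus $q$. As in \eqref{l1},
\begin{equation}\label{gl1}
\sum_{b\mod{rq}}|\gamma_q(b)|\ll x^\eps z.
\end{equation}

We claim that, for all coefficients $|\xi_q|\leq1$,
\begin{equation}\label{disp}
\Sigma\coloneqq\sum_mw\Big(\frac mM\Big)\bigg|\sum_{q\in\CQ}\xi_q\sum_{n\sim N}\beta_n\gamma_q(mn)\bigg|^2\ll x^{-4\delta+\eps}MK^2.
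\end{equation}
Open the square and put $g=(q,q')$. The function of $m$ attached to $q$ and $q'$ is periodic. We write its weighted sum as $\widehat w(0)M$ times its mean, plus a remainder.

\subsection{The contribution of the means}
We have
\[
\sum_{n\sim N}\beta_n\gamma_q(mn)=\frac1{\phi(rq)}\sum_\chi\bar\chi(a_{rq})S_\beta(\chi)\chi(m),
\]
where $\chi$ runs over the characters that occur in $\gamma_q$. Let $\chi'$ be a character that occurs in $\gamma_{q'}$. The mean of $\chi\bar{\chi'}$ is at most $1$, and it vanishes unless $\chi$ and $\chi'$ are induced by the same character modulo $rg$. By the definition of $\gamma_q$, this forces $g>z$.

By the Cauchy-Schwarz inequality and orthogonality modulo $rg$, the sum of $|S_\beta(\chi)S_\beta(\chi')|$ over such pairs is $O((N+rg)N)$. The means therefore contribute
\[
\ll x^\eps M\sum_{z<g\leq2Q}\frac{Q^2}{g^2}\cdot\frac{(N+rg)N}{(rQ)^2}\ll x^\eps MK^2\Big(\frac1z+\frac1K\Big),
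\]
which is acceptable in \eqref{disp}.

\subsection{The contribution of the remainders}
Write $\gamma_q(y)=\sum_b\gamma_q(b)\mathds 1_{y\equiv b\mod{rq}}$, with $b$ running over the reduced classes. The remainders with $(q,q')=g$ add up to
\[
R_g\coloneqq\sum_{\substack{q,q'\in\CQ\\ (q,q')=g}}\xi_q\bar{\xi_{q'}}\sum_{b,b'}\gamma_q(b)\bar{\gamma_{q'}(b')}\sum_{n,n'}\beta_{n'}\bar{\beta_{n}}\Bigg(\sum_{\substack{mn'\equiv b\mod{rq}\\ mn\equiv b'\mod{rq'}}}w\Big(\frac mM\Big)-\frac{\widehat w(0)Mg}{rqq'}\Bigg).
\]
Here $n,n'\in(N,2N]$ satisfy $(n',rq)=(n,rq')=1$ and $nb\equiv n'b'\mod{rg}$.

There are $O(N(1+K/g))$ such pairs $(n,n')$, and the expression in parentheses is $O(1)$ by \eqref{poi}. Using \eqref{gl1}, the identity $Q^2N=XMK^2$, the bound for $X$ in \eqref{LYX}, and $K\geq x^{100\delta}$, we get
\[
\sum_{g>K^{2/3}}|R_g|\ll x^\eps z^2\sum_{g>K^{2/3}}\frac{Q^2N}{g^2}\Big(1+\frac Kg\Big)\ll x^\eps z^2XMK^{5/3}\ll x^{-17\delta}MK^2.
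\]

Now let $g\leq K^{2/3}$. Choose one class $b$ for each $q$, independently and with probability proportional to $|\gamma_q(b)|$, omitting any $q$ with $\gamma_q=0$. Choose the classes $b'$ in the same way, independently of the first choices. By \eqref{gl1}, this expresses $R_g$ as $O(x^\eps z^2)$ times an average of sums $\CR$ of the form in Proposition \ref{key}. In these sums, the data $r,Q,K,\CQ$ are replaced by
\[
rg,\qquad Q/g,\qquad K/g,\qquad\{q/g:\ q\in\CQ,\ g\mid q\}.
\]
The product $rQ$ is unchanged, and $K^{1/3}\leq K/g\leq K$. By the choice of $K_0$, one of the hypotheses (a) and (b) holds. Hence
\[
\sum_{g\leq K^{2/3}}|R_g|\ll x^{\eps-20\delta}z^2\sum_{g\geq1}\frac{MK^2}{g^2}\ll x^{-12\delta+\eps}MK^2.
\]
This proves \eqref{disp}.

\subsection{Completion of the proof}
We choose the $\xi_q$ to remove the absolute values. By the Cauchy-Schwarz inequality in $m$ and \eqref{disp},
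\[
\sum_{q\in\CQ}\bigg|\sum_{m\sim M}\sum_{n\sim N}\alpha_m\beta_n\gamma_q(mn)\bigg|\ll(M\Sigma)^{1/2}\ll x^{-2\delta+\eps}MK\leq\frac{x^{1-2\delta+\eps}}r.
\]
Summing over $r\leq x$ and the $O(\log x)$ values of $Q$ gives Proposition \ref{bil}. This establishes \eqref{goal}, and with it Theorem \ref{maint}.\qed

\begin{thebibliography}{99}
\bibitem{bfi} E. Bombieri, J. B. Friedlander and H. Iwaniec, {\it Primes in arithmetic progressions to large moduli.} Acta Math. 156 (1986), 203--251.
\bibitem{da} H. Davenport, {\it Multiplicative number theory.} Third edition, Graduate Texts in Mathematics 74, Springer, New York, 2000.
\bibitem{dr} S. Drappeau, {\it Sums of Kloosterman sums in arithmetic progressions, and the error term in the dispersion method.} Proc. Lond. Math. Soc. (3) 114 (2017), 684--732.
\bibitem{fi} J. B. Friedlander and H. Iwaniec, {\it Exceptional characters and prime numbers in arithmetic progressions.} Int. Math. Res. Not. 2003, no. 37, 2033--2050.
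\bibitem{gri} S. W. Graham and C. J. Ringrose, {\it Lower bounds for least quadratic nonresidues.} In Analytic number theory (Allerton Park, 1989), Progr. Math. 85, Birkh\"auser, Boston, 1990, 269--309.
\bibitem{gr} A. Granville, {\it Consequences of ``No Siegel zeros''.} Preprint, arXiv:2611.40179.
\bibitem{hb} D. R. Heath-Brown, {\it Hybrid bounds for Dirichlet $L$-functions.} Invent. Math. 47 (1978), 149--170.
\bibitem{hr} H. A. Helfgott and M. Radziwi\l\l, {\it Expansion, divisibility and parity.} Preprint, arXiv:2103.06853.
\bibitem{ik} H. Iwaniec and E. Kowalski, {\it Analytic number theory.} Colloquium Publications 53, American Mathematical Society, Providence, RI, 2004.
\bibitem{ke} B. Kerr, {\it A simpler proof that there are no Landau-Siegel zeros.} Preprint, arXiv:2610.21099.
\bibitem{ma} J. Maynard, {\it Primes in arithmetic progressions to large moduli III: Uniform residue classes.} Mem. Amer. Math. Soc. 306 (2025); arXiv:2006.08250.
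\bibitem{oa1} OpenAI, {\it Uniform exclusion of Landau-Siegel zeros.} Preprint, October 1, 2026, \url{https://github.com/openai/math}.
\bibitem{oa2} OpenAI, {\it The quasi-Riemann hypothesis: a zero-free half-plane $\mathrm{Re}\,s>7/8$.} Preprint, September 30, 2026, \url{https://github.com/openai/math}.
\bibitem{pe} G. I. Perel'muter, {\it Estimate of a sum along an algebraic curve.} Mat. Zametki 5 (1969), 373--380.
\bibitem{po} D. H. J. Polymath, {\it New equidistribution estimates of Zhang type.} Algebra Number Theory 8 (2014), 2067--2199.
\bibitem{sa} S. Sachpazis, {\it Primes in arithmetic progressions under the presence of Landau-Siegel zeroes.} arXiv preprint, November 2025.
\bibitem{wr} T. Wright, {\it Primes in arithmetic progressions and Siegel zeroes.} Preprint, arXiv:2609.35950.
\bibitem{zh} Y. Zhang, {\it Bounded gaps between primes.} Ann. of Math. (2) 179 (2014), 1121--1174.
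\end{thebibliography}

\end{document}
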